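\documentclass{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\bp}{\bar\pi}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rk}{\operatorname{rk}}

\title{Endpoint $L^p$-improving estimates for real-analytic Radon-like operators of every dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
This paper characterizes $L^p \to L^q$ boundedness, $1<p<q<\infty$, for real-analytic Radon-like transforms of arbitrary dimension and codimension. Such an operator is bounded if and only if it and its adjoint are bounded on one-parameter families of Knapp-type sets. No curvature hypothesis or scaling relation is imposed, and no endpoints are lost. The proof analyzes extremizers by means of optimal transport, polynomial partitioning, and differential algebra.
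\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Model cases}

The aim of this paper is to show that Knapp-type examples are the only obstruction to an $L^p-L^q$ inequality for a real-analytic averaging operator, even on the boundary of its Riesz diagram. The operators covered include the following, in all dimensions.
\begin{itemize}
\item Convolution with a submanifold: for $\gamma$ real analytic near $[-1,1]^k$,
\begin{equation} Tf(y) := \int_{[-1,1]^k} f(y+\gamma(t))\,dt. \label{model1} \end{equation}
\item Variable families, such as restricted $k$-plane transforms: for a submersion $\gamma$ which is real analytic near $[-1,1]^{d+k}$,
\begin{equation} Tf(y) := \chi_{[-1,1]^d}(y) \int_{[-1,1]^k} f(\gamma(y,t))\,dt. \label{model2} \end{equation}
\item Weighted global averages: for polynomial $\gamma$ and $P \neq 0$ and real $s$,
\begin{equation} Tf(y) := \int_{\R^k} f(y+\gamma(t))\,|P(t)|^s\,dt. \label{model3} \end{equation}
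\end{itemize}
Call a set or function \emph{definable} if it is described by a first-order formula built from polynomials, real powers, and restrictions of analytic functions to compact cubes. A \emph{Knapp family} is a definable family $(S_\tau)_{0<\tau<1}$ of sets of finite positive measure. Boxes with sides $\tau^{a_1},\ldots,\tau^{a_d}$ and $\tau$-neighborhoods of compact analytic varieties are examples.

\begin{theorem} \label{modelthm}
Let $1<p<q<\infty$. Each of the operators \eqref{model1}--\eqref{model3} maps $L^p$ to $L^q$ if and only if, for all Knapp families, the quotients
\begin{equation}
\frac{\|T\chi_{S_\tau}\|_q}{|S_\tau|^{1/p}} \quad\mbox{and}\quad \frac{\|T^*\chi_{S_\tau}\|_{p'}}{|S_\tau|^{1/q'}} \label{quot}
\end{equation}
remain bounded as $\tau\to0$.
\end{theorem}

\subsection{Results for general double fibrations}

Let $X\subset\R^n$ be open and definable, let $\pi_j:X\to\R^{n_j}$, $j=1,2$, be definable $C^1$ submersions, and let $w>0$ be definable. Define $T$ by
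\begin{equation} \int g\,Tf = \int_X (f\circ\pi_1)(g\circ\pi_2)\,w\,dx. \label{form} \end{equation}
Every real-analytic Radon-like operator is locally of this form.

\begin{theorem} \label{mainthm}
For $1<p<q<\infty$, the following are equivalent.
\begin{itemize}
\item[(a)] $T$ is bounded from $L^p(\R^{n_1})$ to $L^q(\R^{n_2})$.
\item[(b)] For all Knapp families, the quotients \eqref{quot} are $O(1)$ as $\tau\to0$.
\item[(c)] For all Knapp families, they are $o(|\log\tau|^{1/q})$ and $o(|\log\tau|^{1/p'})$, respectively.
\end{itemize}
If the data are semialgebraic and $p,q$ are rational, semialgebraic families suffice.
\end{theorem}

Two consequences can be stated without reference to test sets. Let $\mathcal R$ be the set of $(\frac1p,\frac1q)$ with $1<p<q<\infty$ for which $T:L^p\to L^q$ is bounded.

\begin{theorem} \label{edgethm}
For every operator \eqref{form}:
\begin{itemize}
\item If $1<p<q<\infty$ and $T$ maps $L^{p,1}$ to $L^q$ and $L^p$ to $L^{q,\infty}$, then it maps $L^p$ to $L^q$.
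\item If a segment has one endpoint in $\mathcal R$ and the other in the closure of $\mathcal R$, then all its interior points lie in $\mathcal R$. Thus an edge of the Riesz diagram which meets $\mathcal R$ has its whole relative interior in $\mathcal R$.
\end{itemize}
\end{theorem}

Theorem \ref{mainthm} is a testing criterion. It does not express $\mathcal R$ by a formula in Lie brackets, it gives no effective bound for the norm, and it does not treat data which are merely $C^\infty$.

\subsection{Background}

Sharp $L^p$-improving estimates for curved hypersurfaces go back to Littman \cite{littman}. Christ, Nagel, Stein, and Wainger \cite{cnsw} determined when some improvement occurs. For averages over curves, Tao and Wright \cite{tw}, building on Christ \cite{christ98} and Seeger \cite{seeger}, found the Riesz diagram up to its boundary. Their necessary conditions come from testing on Carnot-Carath\'eodory balls, and they conjectured that these conditions suffice on the boundary as well. Endpoint results for polynomial curves were obtained by Christ, Dendrinos, Stovall, and Street \cite{cdss}.

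The starting point of the present work is Gressman's paper \cite{gr16}, which observed that intermediate dimensions lacked a theory of comparable scope, and which treated several nondegenerate classes up to endpoints. The closest earlier result is Gressman's later testing theorem \cite{gr22}. It characterizes boundedness exactly for algebraic incidence relations, but only on the scaling line determined by small Euclidean balls. It underlies his characterizations of maximally nondegenerate operators \cite{gr23,gr24}; see also Rose \cite{rose} for a multilinear rotational curvature condition. An example in \cite{tw} shows that, already for curves, a Riesz diagram can have vertices off this line and its dual. The form of condition (b) is that of Sawyer's two-weight theorem \cite{sawyer}. The principle that near-extremal sets should have bounded complexity was established for the paraboloid by Christ \cite{christq}.

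\subsection{Approach and organization}

Suppose that (c) holds and $T$ is unbounded. We take extremizers of regularized operators and ask how efficiently they can be covered by definable sets. Proposition \ref{propA} says that raising the complexity of the sets always reduces the logarithm of the inefficiency by any desired factor. Proposition \ref{propB} says that one fixed complexity is optimal up to a constant factor. These statements are incompatible.

The proof of Proposition \ref{propA} adapts Barthe's transport proof of the Brascamp-Lieb inequality \cite{barthe} to attach fields of planes to an extremizer which is sparse. The fields need not be integrable, and an algebraic argument, suggested by Miyaoka's work on destabilizing subsheaves \cite{miyaoka}, replaces them by a foliation. Polynomial partitioning \cite{gk} across the leaves then contradicts extremality. The proof of Proposition \ref{propB} propagates finite jets along chains of fibers, in the spirit of the Segre set method \cite{ber}.

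Section \ref{framesec} collects the definable geometry, and Section \ref{redsec} reduces Theorem \ref{mainthm} to the two propositions. These are proved in Sections \ref{secA} and \ref{secB}. Section \ref{appsec} deduces Theorems \ref{modelthm} and \ref{edgethm}, and Section \ref{algsec} contains the algebra. Throughout,
\[ c_1:=\frac1p,\qquad c_2:=\frac1{q'},\qquad \theta:=\max\left\{\frac{1-c_1}{c_2},\frac{1-c_2}{c_1}\right\}. \]
Thus $0<c_j<1<c_1+c_2$ and $\theta<1$. A constant is \emph{absolute} if it depends only on $p$, $q$, and the dimensions.

\subsection{Sharpness of the logarithm}

The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) are trivial. In (c), $o$ cannot be replaced by $O$. On $(0,1)$, let
\[ Tf(y):=y^{-1/q}\int_y^{\sqrt y}f(x)x^{-1/p'}dx. \]
Then $T\chi_S(y)\lesssim y^{-1/q}\min\{|S|,\sqrt y\}^{1/p}$, and similarly for $T^*$. So the quotients \eqref{quot} are always $O(|\log\tau|^{1/q})$ and $O(|\log\tau|^{1/p'})$. For $S_\tau=(\tau,2\tau)$ the first is comparable to $|\log\tau|^{1/q}$, so $T$ is unbounded.

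\section{General definable framework} \label{framesec}

\subsection{Tools from o-minimal geometry}

Until Section \ref{appsec}, definability refers to the structure generated over the real field by $X,\pi_1,\pi_2,w,t^{1/p},t^{1/q}$, with real parameters allowed. It has countably many formulas, and it is o-minimal and polynomially bounded \cite{miller}. All constructions are uniform in definable families, and constants in $\lesssim$, $\approx$, $O(\cdot)$ depend only on the families involved.

We freely use $C^r$ cell decomposition, definable choice, uniform finiteness, and the power asymptotics of definable functions of one variable \cite{vdm}. We also use the \emph{tube estimate}: within a unit cube, the $\rho$-neighborhood of a definable set with empty interior has measure $O(\rho)$ \cite{yc}. Three further results are needed.
\begin{itemize}
\item \emph{Preparation} \cite{vds}. Given finitely many definable functions $h_l(x',x_n)$, there is a finite definable partition on each part of which $|h_l|\approx a_l(x')|x_n-\vartheta(x')|^{\lambda_l}$. Here $a_l$ and $\vartheta$ are definable, and the graph of $\vartheta$ misses the part.
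\item \emph{Parametrization} \cite{pw,bn}. For each $r$, a definable subset of $(0,1)^n$ is, up to a null set, the union of $O(1)$ images of $(0,1)^n$ under injective definable maps of $C^r$ norm $O(1)$.
\item \emph{Cutting} \cite{cgs,anderson}. Give probability weights to finitely many members of a definable family of subsets of $\R^d$. For $D>1$, $\R^d$ is covered by $O(D^{2d})$ members of another definable family, each of which is crossed by sets of total weight $O(1/D)$. (A set crosses a cell if it meets it without containing it.)
\end{itemize}
Preparation implies that for definable $g$ and any $r$ there is a closed definable set $Z$ with empty interior such that, off $Z$,
\begin{equation} |\partial^\alpha g|\lesssim |g|\,\dist(\cdot,Z)^{-|\alpha|},\qquad |\alpha|\le r. \label{reg} \end{equation}
Indeed, on a cell where $g$ is prepared and $\partial_ng$ has one sign and is monotone in $x_n$, $g$ has constant order of magnitude on the middle half of any vertical segment. This bounds $\partial_n g$ at the midpoint. Now permute the variables and iterate. The same $Z$ works after any diagonal rescaling of the coordinates.

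\subsection{Boxes}

Write $du/u$ for $\prod_l du_l/u_l$.

\begin{lemma} \label{boxlem}
Let $A\subset\R^n$ and $h:A\to(0,\infty)$ be definable. Up to a null set, $A$ is a union of $O(1)$ disjoint open definable pieces, each with a definable diffeomorphism $u$ into $(0,\infty)^n$, such that $u_l$ depends only on $x_1,\ldots,x_l$, the function $|\partial u_l/\partial x_l|$ is comparable to a monomial in $u_1,\ldots,u_l$, and $h$ is comparable to a monomial in $u$. For a constant $K\ge2$ and every $t$ in the image of $u$, the \emph{box}
\[ P_t:=\{x: K^{-1}<u_l(x)/t_l<K \mbox{ for all } l\} \]
has $du/u$-measure $\approx1$. (Monomials may have real exponents, and coefficients depending definably on parameters.)
\end{lemma}

\begin{proof}
Induct on $n$, allowing finitely many functions $h$. By preparation we may assume that $A$ is given over its base by $\alpha(x')<\pm(x_n-\vartheta(x'))<\beta(x')$ with $0\le\alpha<\beta\le\infty$, and that $h\approx a(x')|x_n-\vartheta|^\lambda$. We may also assume that $\beta\le2\alpha$ everywhere or nowhere. In the first case put $u_n:=1+(|x_n-\vartheta|-\alpha)/(\beta-\alpha)$, and in the second $u_n:=|x_n-\vartheta|$. Apply the inductive hypothesis to those of $a,\alpha,\beta,\beta-\alpha$ which are positive and finite. Over a box of the base, $u_n$ ranges over intervals whose endpoints have ratio at least $2$ and vary by bounded factors. This gives the last assertion after enlarging $K$.
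\end{proof}

A \emph{sized family} is a definable family of pairs $(S,V)$ with $|S|\le V<\infty$. The boxes of a definable family of sets form a sized family with $V\approx|P_t|$. As there are countably many formulas, we can fix sized families $\cB_1\subset\cB_2\subset\cdots$ in $\R^{n_1}$ such that $\cB_1$ contains all cubes and the boxes of any definable family lie in some $\cB_k$.

\subsection{Consequences of the testing condition}

Let $(S,V)$ belong to a sized family. Split $X$ into finitely many pieces on which $(\pi_2,v)$ is a coordinate system, $v$ being a subset of the standard coordinates. Apply Lemma \ref{boxlem} in these coordinates to $\pi_1^{-1}(S)$ and the density of $w\,dx$. We obtain monomials $b(t)$ and $m(t)$ such that $|\pi_2P_t|\lesssim b$, the $\pi_2$-fibers of $P_t$ have weighted measure $\lesssim m$, and $w(P_t):=\int_{P_t}w\approx mb$. Put
\begin{equation} \varphi(t):=m\,b^{1/q}V^{-1/p}=\frac{mb}{V^{c_1}b^{c_2}}. \label{phidef} \end{equation}
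By H\"older's inequality, the contribution of $P_t$ to $T\chi_S$ has $L^q$ norm $\approx\varphi(t)$. Fix a maximal logarithmically separated \emph{net} of values of $t$ whose boxes cover the pieces.

\begin{lemma} \label{clusterlem}
Let $T$ and $(S,V)$ vary in a definable family. Suppose that $\|T\chi_S\|_q=o(|\log\tau|^{1/q})V^{1/p}$ along every definable curve in the family with parameter $\tau$. Then $\varphi\lesssim1$, and for $0<\epsilon<1$ the set $\{\varphi\ge\epsilon\}$ is a union of $O(1)$ sets of logarithmic diameter $O(\log(2/\epsilon))$. Consequently the sum of $\varphi$ over net points with $\varphi<\epsilon$ is $O(\epsilon^{1/2})$, and
\begin{equation} \|T\chi_S\|_q\lesssim V^{1/p}. \label{sizedtest} \end{equation}
\end{lemma}

\begin{proof}
For disjoint boxes, positivity gives $\sum\varphi(t)^q\lesssim\|T\chi_S\|_q^qV^{-q/p}$. If $\varphi$ were unbounded, definable choice would give a curve on which $\sup\varphi\ge1/\tau$, which is excluded. Let $R(\epsilon)$ be the supremum of $t_l/t_l'$ over the family, over $l$, and over $t,t'$ in a common component of $\{\varphi\ge\epsilon\}$. If $R(\epsilon)=\infty$, there is a curve along which such a ratio exceeds $1/\tau$. There are then $\gtrsim|\log\tau|$ disjoint boxes with $\varphi\ge\epsilon$, which is also excluded. So $R$ is finite and definable, whence $R(\epsilon)\lesssim\epsilon^{-O(1)}$. The remaining claims follow by dyadic summation.
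\end{proof}

Thus (c) implies \eqref{sizedtest} for all sized families, together with its dual. Nothing else about (c) will be used.

\section{Reduction of boundedness to covering estimates} \label{redsec}

\subsection{Extremizers}

Suppose that $T$ is unbounded. For an integer $\nu$, restrict \eqref{form} to the set where $|x|$, $|\pi_j|$, and $w$ are less than $\nu$, replace $\pi_j$ by $\pi_j+v_j/\nu$, and average over $v_j$ in unit cubes. The resulting operators form a definable family of the type \eqref{form}. By Minkowski's inequality they satisfy \eqref{sizedtest} and its dual uniformly, so Lemma \ref{clusterlem} applies to them. By Fatou's lemma their norms $\Lambda$ tend to infinity.

From now on $T,X,n,\pi_j,w$ refer to these operators. All objects are sequences in $\nu$, and statements are made along a fixed nonprincipal ultrafilter. A definable object is a sequence drawn from one definable family. We have
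\begin{equation} w(\Xi)\le\Lambda|\pi_1\Xi|^{c_1}|\pi_2\Xi|^{c_2},\qquad \Xi\subset X. \label{norm} \end{equation}
Each operator has a bounded, compactly supported kernel, so it is compact and its norm is attained. Hence there are probability densities $f_j$ for which
\[ d\mu:=\Lambda^{-1}(f_1\circ\pi_1)^{c_1}(f_2\circ\pi_2)^{c_2}\,w\,dx \]
is a probability measure. By the case of equality in H\"older's inequality, its marginals are $\mu_j=f_j\,dy$. Testing on $(g_jf_j)^{c_j}$ gives
\begin{equation} \int (g_1\circ\pi_1)^{c_1}(g_2\circ\pi_2)^{c_2}d\mu\le\Big(\int g_1d\mu_1\Big)^{c_1}\Big(\int g_2d\mu_2\Big)^{c_2},\qquad g_j\ge0. \label{hyper} \end{equation}

Say that $(S,V)$ \emph{$L$-covers} $y\in\R^{n_j}$, and also the points of $X$ above $y$, if $y\in S$ and $f_j(y)V\le e^L$. Let $\lambda_k$ be the least positive integer $L$ such that some $e^L$ or fewer members of $\cB_k$ $L$-cover mass at least $\frac14$. By \eqref{sizedtest}, one member of a sized family $L$-covers mass $O(e^L/\Lambda)$. So for each $k$, $\lambda_k\to\infty$ with $\nu$.

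\subsection{Propagation of covers}

\begin{lemma} \label{steplem}
Let $(S,V)$ belong to a sized family in $\R^{n_1}$, and let $L\to\infty$. Apart from mass $e^{-2L}$, the points of $X$ which it $L$-covers form a set $G$ with the following properties, where $C$ is absolute.
\begin{itemize}
\item $G$ is covered by $O(L^n)$ boxes $P_t\subset\pi_1^{-1}(S)$ with $w(P_t)\ge e^{-CL}\Lambda V^{c_1}b^{c_2}$. On $G\cap P_t$, the quantities $f_1V$ and $f_2b$ lie between $e^{-CL}$ and $e^{CL}$, and $d\mu\le e^{CL}du/u$.
\item $\pi_2G$ is $CL$-covered by $O(1)$ members of a sized family in $\R^{n_2}$.
\end{itemize}
The same holds with the indices exchanged.
\end{lemma}

\begin{proof}
For $a>0$ and $E\subset\R^{n_2}$,
\[ \mu\big(P_t\cap\{f_1V\le a\}\cap\pi_2^{-1}E\big)\lesssim\Lambda^{-1}\varphi(t)\,a^{c_1}b^{c_2-1}\int_{E\cap\pi_2P_t}f_2^{c_2}. \]
In particular the covered part of $P_t$ has mass $O(e^L\varphi/\Lambda)$. By Lemma \ref{clusterlem} we may discard the net boxes with $\varphi<e^{-7L}$, which leaves $O(L^n)$. We then discard those with $\varphi<\Lambda e^{-4L}$. Taking $E=\{f_2b>e^{CL}\}$ gives mass $O(e^{L-C(1-c_2)L})$, which may also be discarded. The sets where $f_1V$ or $f_2b$ is below $e^{-CL}$ are handled likewise. The density bound follows from $\varphi\lesssim1$.

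The set of $y$ for which $u_l(y)/t_l\in(R^{-1},R)$ for all $l\le n_2$ has measure $O(R^{C'}b(t))$, and $b$ varies on it by a factor $O(R^{C'})$, where $C'$ depends on the family. These sets form a sized family. By Lemma \ref{clusterlem}, $O(1)$ of them with $R=e^{L/C'}$ cover $\pi_2G$.
\end{proof}

\begin{lemma} \label{fewlem}
If at most $e^L$ members of a sized family $L$-cover $\mu_1$-mass $\frac14$, then $O(1)$ members of another sized family $CL$-cover mass $\frac12$, with $C$ absolute.
\end{lemma}

\begin{proof}
Let $y_0,y_1,\ldots$ be the Markov chain alternating between $\R^{n_1}$ and $\R^{n_2}$ in which consecutive terms have the joint law given by $\mu$. Iterating Lemma \ref{steplem} assigns to each set of the cover $O(1)$ descendants at time $k$. Outside an event of probability $o(1)$, whenever a set $L$-covers $y_0$, one of its descendants $C^kL$-covers $y_k$. If $m_k$ is the mass covered at time $k$, \eqref{hyper} gives $m_{k+1}\ge m_k^\theta-o(1)$. After an absolute number of steps we may therefore assume that the original cover has mass at least $0.9$. Assign to each covered $y_0$ one set which covers it.

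By \eqref{hyper}, the conditional expectations are contractions $L^p(\mu_1)\to L^q(\mu_2)$ and $L^{q'}(\mu_2)\to L^{p'}(\mu_1)$. Put $r:=\max\{p,q'\}$ and $\eta:=(4n_1r)^{-1}$. By Jensen's inequality, each step multiplies any exponent $\ge r$ by at least $\min\{q/p,p'/q'\}>1$. So for an absolute even $k$,
\[ \mathbb P(y_0\in H,\ y_k\in E)\le\mu_1(H)^{1/r}\mu_1(E)^{1-\eta}. \]
Apply the cutting theorem to the descendants at time $k$. For each cell, the $y_0$ having a descendant which crosses it form a set of mass $O(1/D)$. Assign each point of $\R^{n_1}$ to one cell containing it. The probability that the cell of $y_k$ is crossed by a descendant of $y_0$ is then $O(D^{-1/r}D^{2n_1\eta})$, which is less than $0.1$ for a large constant $D$. So with probability at least $\frac12$, the cell of $y_k$ is contained in a descendant which $C^kL$-covers $y_k$. Give each such cell the least $V$ of a descendant containing it. These pairs lie in a sized family.
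\end{proof}

\subsection{Proof of Theorem \ref{mainthm} up to two propositions}

\begin{proposition} \label{propA}
For every $k$ and $\epsilon>0$ there is $k'$ with $\lambda_{k'}\le\epsilon\lambda_k$.
\end{proposition}

\begin{proposition} \label{propB}
Suppose that for each $i$, $\mu_1$-mass $\frac12$ is $L_i$-covered by $O(1)$ members of a sized family, where the number and the family may depend on $i$. Suppose also that $L_{i+1}\le L_i/2$. Then there are $k$ and $C$ such that $\lambda_k\le CL_i$ for all large $i$.
\end{proposition}

By Proposition \ref{propA} and Lemma \ref{fewlem}, there are such covers with $L_i\le\lambda_i/i$. Proposition \ref{propB} then gives $\lambda_k\le C\lambda_i/i\le C\lambda_k/i$ for all large $i$. This contradiction proves Theorem \ref{mainthm}.

\subsection{Asymptotic conventions} \label{convsec}

In both remaining proofs, objects depend on a second index $i$. Statements hold along the iterated ultrafilter in which $\nu\to\infty$ first and then $i\to\infty$. An object is \emph{admissible} if for each $i$ it lies in one definable family, and \emph{uniform} if the family is also independent of $i$. The notation $A\preceq B$ means:
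\begin{itemize}
\item in Section \ref{secA}, that $|A|\le e^{\epsilon L}|B|$ for every $\epsilon>0$, with $L$ as fixed there;
\item in Section \ref{secB}, that $|A|\le e^{CL_i}|B|$ for some $C$ independent of $i$ and $\nu$.
\end{itemize}
We write $A\prec B$ if $B\preceq A$ fails. Quantities $\preceq1$ are \emph{bounded} and those $\prec1$ are \emph{negligible}. Constants depending on $i$ are bounded. The bounded numbers form a valuation ring $\cO$, and \emph{residues} are taken modulo negligible quantities.

Balls have radius $\succeq1$ unless a radius is specified, and to \emph{shrink} is to pass to such a subball. A map on a ball is \emph{tame} if its derivatives of each fixed order are bounded. For a tame immersion, submersion, or coordinate system, the least singular value must also be $\succeq1$. A function $g$ is \emph{regular} if it vanishes identically, or if it varies by a factor less than $2$ and $\partial^\alpha g\preceq g$ for all $\alpha$. By \eqref{reg}, countably many admissible functions can be made regular by shrinking: at index $i$, treat the first $i$ of them to order $i$. We do this without comment for all functions which arise.

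Let $\Phi$ be an admissible diffeomorphism of a ball $U$ into $X$. After shrinking,
\begin{equation} \pi_j\circ\Phi=\Phi_j\circ\bp_j, \label{factor} \end{equation}
where $\bp_j$ is an admissible tame submersion, and $\Phi_j$ has bounded multiplicity and Jacobian comparable to a constant $J_j$. To see this, choose the largest maximal minor of $D(\pi_j\circ\Phi)$. Ratios of the other minors to it are tame, so the fibers are tame graphs over the remaining variables. Let $\bp_j$ be the projection along the fibers to a coordinate slice.

\section{Improving a cover} \label{secA}

We prove Proposition \ref{propA}. Let $L:=C\lambda_k$ be given by Lemma \ref{fewlem}, put $\delta:=e^{-L}$, and suppose that $\lambda_{k'}>\epsilon L+1$ for all $k'$. Lemma \ref{steplem} gives a set $G$ of mass at least $\frac12-o(1)$. Fix $k'$. While some member of $\cB_{k'}$ $\epsilon L$-covers a remaining part of $G$ of mass at least $e^{-\epsilon L}$, remove that part. There are at most $e^{\epsilon L}$ removals, so they remove mass less than $\frac14$.

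Let $k'\to\infty$ slowly with $\nu$, and pigeonhole. We obtain a set $G'$ of mass at least $L^{-O(1)}$, contained in one box, on which $f_j\circ\pi_j\approx t_j$ for constants $t_j$, and such that
\begin{equation} \mbox{no member of any $\cB_{k'}$ $\epsilon L$-covers a part of $G'$ of mass $e^{-\epsilon L}$.} \label{avoid} \end{equation}
The set $G'$ does not depend on $i$.

\subsection{Broad charts}

A measure is \emph{broad} if for each $c>0$ there is $\epsilon(c)>0$ such that admissible sets of volume at most $\delta^c$ have mass at most $\delta^{\epsilon(c)}$.

\begin{lemma} \label{broadlem}
Let $\sigma$ be a measure on a cube in $\R^N$ with mass $\succeq1$ and density at most $\delta^{-C}$. There are an injective admissible tame map $\Psi$ of $(0,1)^N$ into the cube, and a restriction of $\sigma$ of mass $\succeq1$ carried by its image, whose pullback is broad and has density at most $\delta^{-C-1}$.
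\end{lemma}

\begin{proof}
Consider all such pairs, broad or not, for which $\Psi$ has $C^i$ norm $O(1)$ at index $i$. To each, associate the limiting exponent of $\delta^{-1}$ in the supremum of the pulled-back density. The infimum of these exponents is nonnegative, and it is attained: from a minimizing sequence, use the $l(i)$-th term at index $i$, where $l(i)\to\infty$ slowly.

For a minimizer, suppose that an admissible set of volume at most $\delta^c$ has mass $\succeq1$. Then so does the image of one of its parametrizing maps $\psi$. The Jacobian of $\psi$ is $O(1)$-Lipschitz and has integral at most $\delta^c$, so it is $O(\delta^{c/(N+1)})$. Then $\Psi\circ\psi$ has a smaller exponent, which is impossible. Hence all such sets have negligible mass, and the same diagonal argument gives a uniform $\epsilon(c)$.
\end{proof}

By the tube estimate, the shrinkings of Section \ref{convsec} can be made so as to retain mass $\succeq1$ for a broad measure.

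Apply Lemma \ref{broadlem} to $\mu|_{G'}$ in box coordinates, and shrink. We obtain $\Phi:U\to X$ satisfying \eqref{factor}, under which $w\,dx$ pulls back to a density comparable to a constant $J$. We also obtain a compact set $E\subset U$ with $\Phi(E)\subset G'$ which carries a broad measure of mass $\succeq1$. Put $E_j:=\bp_jE$. The definition of $\mu$, the normalization of $f_j$, and \eqref{norm} give
\[ J|E|\,t_1^{c_1}t_2^{c_2}\succeq\Lambda,\qquad t_jJ_j|E_j|\preceq1,\qquad J\preceq\Lambda J_1^{c_1}J_2^{c_2}. \]
Hence $|E|\succeq|E_1|^{c_1}|E_2|^{c_2}$.

If $|E|\succeq1$, then $|E_1|\succeq1$, and the admissible set $\pi_1\Phi(U)$ has measure $\preceq1/t_1$. After shrinking, the image of the ball lies in a single box of this set. This contradicts \eqref{avoid}. So if $d,d_1,d_2$ are the limiting exponents of $\delta$ in $|E|,|E_1|,|E_2|$, then
\begin{equation} 0<d\le c_1d_1+c_2d_2<\infty. \label{sparse} \end{equation}

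\subsection{Fields of planes from optimal transport}

By the theorems of Brenier and McCann \cite{brenier,mccann}, there is a $1$-Lipschitz convex function $\phi_j$ whose Alexandrov Hessian $H_j$ satisfies $\det H_j\approx|E_j|^{-1}$ almost everywhere on $E_j$. Since $\phi_j$ is a supremum of affine functions of slope at most one,
\[ \Theta:=\phi_1\circ\bp_1+\phi_2\circ\bp_2+A|x|^2 \]
is convex for some bounded $A$. Its gradient is bounded, so $\int_U\det D^2\Theta\preceq1$. If $A$ is large enough, it follows that on half of $E$,
\begin{equation} \det\Big(I+\sum_jD\bp_j^{\,T}H_j\,D\bp_j\Big)\preceq|E|^{-1}. \label{detbound} \end{equation}
Pigeonholing, we pass to a subset $E'$ of mass $\succeq1$ on which the eigenvalues of $I+H_j$ have constant order of magnitude. Let $\kappa_{jl}\ge0$ be their exponents as powers of $\delta^{-1}$, so that $\sum_l\kappa_{jl}\ge d_j$. Let $\beta_j$ be a measurable orthonormal eigenframe on $E_j$.

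Let $v_1,v_2$ be independent and uniform in unit cubes of matrices, and let $\hat\mu$ be the product of $\mu$ with their laws. Push forward the part of $\hat\mu$ over $E'$ by
\[ (x,v_1,v_2)\mapsto\big(x,\ \beta_1(\bp_1x)+\delta v_1,\ \beta_2(\bp_2x)+\delta v_2\big). \]
Lemma \ref{broadlem} gives a broad measure $\sigma$ on a ball $U'\subset\R^N$. The components of the chart are tame functions $(x,B_1,B_2)$ on $U'$. After shrinking, $x$ is a tame submersion: otherwise its image would be an admissible set of negligible volume and mass $\succeq1$, contrary to the broadness on $E$.

Let $\cK$ be the countable field generated by the coordinates $\xi_1,\ldots,\xi_N$ of $U'$ and all derivatives of $\bp_j\circ x$ and $B_j$. Make its elements regular. Differentiation then preserves bounded and negligible elements, so it descends to the residue field $\cF$. Let $\Omega_j\subset\bigoplus_a\cF\,d\xi_a$ be spanned by the residues of the differentials of $(\bp_j\circ x,B_j)$. Choose a tuple $y^j$ of $N_j$ of these components giving a basis.

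Let $A_{j,s}\subset\Omega_j$ be spanned by the residues of the forms $B_{jl}\cdot d(\bp_j\circ x)$ with $\kappa_{jl}>s$, where $B_{jl}$ is the $l$-th vector of $B_j$. For fixed $j$ these forms are independent, so $\int_0^\infty\dim A_{j,s}\,ds\ge d_j$. Now take any collection of the forms, for both values of $j$, whose residues are independent. At a point carrying $\sigma$, \eqref{detbound} and the Cauchy-Binet formula show that their exponents $\kappa_{jl}$ have sum at most $d$. Choosing the collection greedily gives $\int_0^\infty\dim(A_{1,s}+A_{2,s})\,ds\le d$. By \eqref{sparse}, for some $s$,
\begin{equation} 0<\dim(A_{1,s}+A_{2,s})\le c_1\dim A_{1,s}+c_2\dim A_{2,s}. \label{planes} \end{equation}

\subsection{Construction of an approximate foliation}

By \eqref{planes} and Proposition \ref{algprop} of the appendix, there are a countable purely transcendental extension $\cG$ of $\cF$ and commuting derivations $D_1,\ldots,D_e$ of $\cG$ with the properties listed there. Put $r:=N-e$ and $k_j:=r+e_j-N_j$, where $e_j$ is the rank of $(D_ay^j)$. Then \eqref{gain} becomes
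\begin{equation} \gamma:=r(c_1+c_2-1)-c_1k_1-c_2k_2>0. \label{gap} \end{equation}

\begin{lemma} \label{liftlem}
There is $c>0$ such that for every $\xi_0\in U'$ and every integer $R$ there is a polynomial map $z$ into $\R^r$, which is a tame submersion near $\xi_0$, satisfying
\[ |z-Q_j(y^j,z^j)|\preceq\delta^c+|\xi-\xi_0|^R,\qquad j=1,2. \]
Here $z^j$ consists of $k_j$ components of $z$, and $z$ and $Q_j$ have degree at most $R$.
\end{lemma}

\begin{proof}
Adjoin variables to $\cK$, measuring a polynomial by its largest coefficient, so that the residue field becomes $\cG$. Lift the values of $D_a$ on $\xi$ and on the new variables. With the chain rule on $\cK$, this defines derivations $\tilde D_a$ with $\tilde D_ag\preceq g$ for all $g$.

Lift finitely many generators of $\cF(D^\alpha\xi)$ over $\cF$, including $\xi$, to elements $g_l$. Let $\mathcal A$ be the local ring generated by them and the bounded part of $\cK$. For small $c>0$, the ideal $I:=\{g\preceq\delta^c\}$ satisfies the following finitely many conditions: $\tilde D_ag_l\in\mathcal A+I$; $[\tilde D_a,\tilde D_b]g_l\in I$; and the minors of $(\tilde D_ay^j)$ of size $e_j+1$ lie in $I$. Hence the $\tilde D_a$ preserve $\mathcal A+I$ and commute on it modulo $I$.

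Consider the homomorphism into formal power series
\[ \mathcal E:=\exp(s_1\partial_{e+1})\cdots\exp(s_r\partial_N)\exp(t_1\tilde D_1)\cdots\exp(t_e\tilde D_e), \]
where the $\partial_a$ annihilate the new variables. Evaluate its coefficients at $\xi_0$, substituting for those variables real numbers whose residues are algebraically independent over $\cF$. Then $(s,t)\mapsto\mathcal E\xi$ is an invertible formal change of variables over $\cO$. By the chain rule, $\mathcal Ey^j$ is the Taylor series of $y^j$ in the coordinates $(s,t)$.

Since $\partial_{t_a}\mathcal Ey^j\equiv\mathcal E\tilde D_ay^j$ modulo $I$, the Jacobian matrix of $(y^j,s)$ has an invertible minor of size $r+e_j=N_j+k_j$, and all larger minors vanish modulo $I$. The minor may be chosen to involve $y^j$ and $k_j$ components $s^j$ of $s$. The formal implicit function theorem over $\cO/\delta^c\cO$ expresses $s$ as a power series in $(y^j,s^j)$. Truncate this series and the series of $s$ in $\xi-\xi_0$.
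\end{proof}

\subsection{Partitioning across the leaves}

Let $\epsilon_0:=\epsilon(c/3)$ be the broadness exponent of $\sigma$, and put $h:=\epsilon_0/(4r)$. Choose $\eta>0$ small, then $R>c/\eta$, then a large integer $D$. Take a ball $Q$ of radius $\delta^\eta$ with $\sigma(Q)\succeq\delta^{N\eta}$, and apply Lemma \ref{liftlem} at its center. The $z$-image of any level set of $y^j$ in $Q$ lies within distance $\preceq\delta^c$ of the image of $\R^{k_j}$ under a polynomial map of degree at most $R$.

For an absolutely continuous measure on $\R^r$, there is a polynomial of degree at most $D$ whose zero set has $O(D^r)$ complementary components, each carrying a fraction $O(D^{-r})$ of the mass \cite{gk,guth}. A polynomial image as above meets at most $C_RD^{k_j}$ of them \cite{warren}. Partition $z_*(\sigma|_Q)$ in this way, delete the $\delta^{c/2}$-neighborhood of the zero set, and repeat in each part. Continue for $m$ generations, where $D^m\approx\delta^{-h}$.

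There are at most $\delta^{-2rh}$ deletions, each of mass at most $\delta^{\epsilon_0}$. If $N\eta<\epsilon_0/2$, mass $\succeq\delta^{N\eta}$ survives. The final parts pull back to disjoint sets $\Delta$ with $\hat\mu(\Delta)\le(CD^{-r})^m$. Each fiber of $\hat\pi_j:=(\pi_j,v_j)$ determines $y^j$ up to boundedly many choices. So it meets $\preceq(C_RD^{k_j})^m$ of the sets $\Delta$.

By Jensen's inequality, \eqref{hyper} also holds for $\hat\mu$ and its marginals $\hat\mu_j$ under $\hat\pi_j$. With $\bar c:=c_1+c_2$, H\"older's inequality therefore gives
\begin{align*}
\delta^{N\eta}(C^{-1}D^r)^{m(1-1/\bar c)}\preceq\sum_\Delta\hat\mu(\Delta)^{1/\bar c}
&\le\prod_j\Big(\sum_\Delta\hat\mu_j(\hat\pi_j\Delta)\Big)^{c_j/\bar c}\\
&\preceq\prod_j(C_RD^{k_j})^{mc_j/\bar c}.
\end{align*}
Thus $h\gamma\le\bar cN\eta+O_R(1/\log D)$. For small $\eta$ and large $D$ this contradicts \eqref{gap}, which proves Proposition \ref{propA}.

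\section{Bounding the complexity of a cover} \label{secB}

\subsection{Reduction to a single chart}

We prove Proposition \ref{propB}. At level $i$, Lemma \ref{steplem} gives a set $G_i$ of mass at least $\frac12-o(1)$. To each of its points assign a pair $(S,V)$ and a piece with coordinates $u^i$. Write $\psi^i$ for the first $n_2$ components of $u^i$; these are coordinates on the base of the piece.

Call $x$ \emph{$(i,k)$-good} if $\pi_1$ maps the ball of radius $e^{-kL_i}$ about $x$, in the coordinates $u^i/u^i(x)$, into a member $(S^*,V^*)$ of $\cB_k$ with $V^*\le e^{L_i}V$. This is a definable condition. The $(i,k)$-good part of $G_i$ is $2L_i$-covered by $e^{CkL_i}$ members of $\cB_k$, with $C$ absolute. The ultralimit of $\mu$ extends to a countably additive (Loeb) measure on sequences $x=(x_\nu)$. It therefore suffices to show that for almost every $x$ there is $k$ such that $x$ is $(i,k)$-good for all $i\ge k$ with $x\in G_i$.

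For $x\in G_i$, let $U_i$ be the ball of radius $e^{-C_0L_i}$ about $x$ in the coordinates $u^i/u^i(x)$, where $C_0$ is a large absolute constant. By Lemma \ref{steplem} and the tube estimate, the $e^{-(C_0-1)L_i}$-neighborhood of a definable set with empty interior meets $G_i$ in mass $o(1)$. So, by \eqref{reg}, for almost every $x$ each of countably many given definable functions is regular on every $U_i$, with logarithmic derivative at most $e^{C_0L_i}$. We include the indicators of the pieces and of the good sets, all the $u^{i}$, and all singular values considered below. In particular, if $i_0<i$ and $x\in G_{i_0}\cap G_i$, then for an absolute $C_1$,
\begin{equation}
\frac{|du^i/u^i|}{|du^{i_0}/u^{i_0}|}\ \mbox{ and }\ \frac{|d\psi^i/\psi^i|}{|d\psi^{i_0}/\psi^{i_0}|}\ \mbox{ lie between } e^{\pm C_1L_{i_0}} \mbox{ on } U_i. \label{compare}
\end{equation}
Here the logarithmic differentials are taken componentwise and evaluated on any tangent vector.

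If the claim fails at such an $x$, there is a sequence of levels $i$, with $k_i\to\infty$, for which $U_i$ contains no $(i,k_i)$-good point. Take the ultrafilter in $i$ on this sequence, and let $\Phi:U\to X$ be the chart of $U_i$, rescaled to unit size. We will construct
\begin{equation} \mbox{a uniform set } S^*\subset\pi_1\Phi(U) \mbox{ containing $\pi_1\Phi(U'')$ for a ball $U''\subset U$.} \label{goal} \end{equation}
After shrinking $U''$, its image lies in one box of $S^*$. The center of $U''$ is then $(i,k)$-good for a fixed $k$, which is the desired contradiction.

We may assume \eqref{factor}. By \eqref{norm} and the lower bound for $w(P_t)$ in Lemma \ref{steplem},
\begin{equation} \frac{w(\Xi)}{w(\Phi(U))}\preceq\Big(\frac{|\pi_1\Xi|}{J_1}\Big)^{c_1}\Big(\frac{|\pi_2\Xi|}{J_2}\Big)^{c_2}\qquad\mbox{for all }\Xi\subset X. \label{critical} \end{equation}

\subsection{Two auxiliary lemmas}

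Let a ball $\mathbb B$ be identified admissibly with an open set in a space with coordinates $(a,v)$, $v\in\R^m$. Lengths of tangent vectors are measured in $\mathbb B$, and $d_v$ denotes the differential along the fibers of $a$. Let $\cC$ be the class of functions $h(\mathcal J_r(a),v)$, where $h$ is uniform and $\mathcal J_1\subset\mathcal J_2\subset\cdots$ are given finite lists of admissible functions. Shrinking if necessary, choose a finite list $G_0$ of bounded members of $\cC$ for which the rank of the residue of $d_vG_0$ is as large as possible.

\begin{lemma} \label{roomlem}
Let $g$ be an $m$-tuple of bounded members of $\cC$, with $d_vg$ invertible and $|d_vG_0|\preceq|d_vg|$ on every vector. Suppose that the least singular value $\rho_0$ of $d_vg$ is negligible. Given finitely many members of $\cC$, there is $\rho\succ\rho_0$ such that the following holds after shrinking $\mathbb B$.

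The pair $(a,g)$ is a coordinate system on a set $\mathbb B_\rho$ whose image is obtained from that of $\mathbb B$ by changing $g$ by less than $\rho$ at fixed $a$. The given functions are $C^2$ and of constant order of magnitude there. Moreover, if $\rho_0\prec r\le\rho$, then each fiber of $\mathbb B_r$ has $g$-volume $\succ$ that of the fiber of $\mathbb B$.
\end{lemma}

\begin{proof}
Let $\mathcal J$ be a list large enough for all the functions involved. Decompose the space of $(\mathcal J,v)$ into uniform cells on which these functions are $C^2$ and on which $g(\mathcal J,\cdot)$ is injective when nondegenerate. We may assume that $\mathbb B$ maps into one cell. For fixed $\mathcal J$, regard the given functions as functions of $g$. Let $Z_{\mathcal J}$ be a nonempty set as in \eqref{reg} which contains the boundary of their domain.

The function $\varrho:=\dist(g,Z_{\mathcal J})$ belongs to $\cC$. After shrinking, it is positive and regular, and $|\nabla_g\varrho|=1$. Divide it by one of its values to obtain a bounded $h\in\cC$. By the choice of $G_0$, $d_vh$ is a bounded combination of $d_vg$ plus a negligible covector. Hence $1/\varrho\approx|\nabla_gh|\prec1/\rho_0$. Take $\rho$ to be a small multiple of $\varrho$, and apply \eqref{reg}.

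On a fiber of $\mathbb B$, the inverse of $g$ is bounded and its derivative has norm $\approx1/\rho_0$. By \eqref{reg}, its domain contains no ball of radius $\succ\rho_0$. By the tube estimate, the domain occupies a fraction $\preceq\rho_0/r$ of each cube of side $r$. This gives the last assertion.
\end{proof}

The next lemma is a version of a standard fact about differential modules over valued fields \cite{kedlaya}.

\begin{lemma} \label{wronlem}
Let $\zeta_1,\ldots,\zeta_s$ be commuting tame admissible vector fields, and let $G$ be a finite list of bounded admissible functions. After shrinking, the forms $d(\zeta^\alpha G)$ are combinations, with bounded regular coefficients, of finitely many of them.
\end{lemma}

\begin{proof}
Work over a countable field of regular functions closed under differentiation and positive roots. By commutativity, it suffices to treat one field $\zeta$ and one tame form $\omega$. Let $\mathcal L$ be the Lie derivative, and let $\mathcal L^m\omega=\sum_{l<m}\alpha_l\mathcal L^l\omega$ be the first linear relation. We must show that $\lambda:=\max_l|\alpha_l|^{1/(m-l)}$ is bounded.

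If it is not, then $\lambda^{-1}\mathcal L$ preserves the lattice spanned by the $\lambda^{-l}\mathcal L^l\omega$, $l<m$. It acts linearly on the residues, by a companion matrix which is not nilpotent. On the lattice of all tame forms in the same space, its residue is zero. By the Smith normal form, the two lattices have bases which differ by a diagonal matrix $t$. The two matrices of $\lambda^{-1}\mathcal L$ then differ by conjugation by $t$ and by the negligible term $\lambda^{-1}t^{-1}\zeta t$. So their residues have the same characteristic polynomial, which is a contradiction.
\end{proof}

\subsection{Directions invisible to both projections}

\begin{lemma} \label{kernellem}
After shrinking $U$, there is a tuple $\kappa$ of uniform functions on $X$ such that $(\bp_1,\bp_2,\kappa\circ\Phi)$ is a tame immersion.
\end{lemma}

\begin{proof}
Consider the $n-n_1$ singular values of $d\psi^i/\psi^i$ on $\ker d\pi_1$, relative to $|du^i/u^i|$. Let $m$ of them be negligible; we may assume $m>0$. Put $C_2:=4C_1+3$, and fix a level $i_0$ at which these $m$ values are at most $\delta_0^{C_2}$, where $\delta_0:=e^{-L_{i_0}}$. The number $\delta_0$ is negligible, and $\psi:=\psi^{i_0}/\psi^{i_0}(x)$ is uniform.

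By \eqref{compare}, $d\psi$ restricted to $\ker d\bp_1$ has $m$ singular values $\preceq\delta_0^{C_2-3C_1}$, and the others are $\succeq\delta_0^{C_1}$. Choose $n-n_1-m$ components $\psi'$ of $\psi$ whose differentials have the largest wedge product on $\ker d\bp_1$, and put $a:=(\pi_1,\psi')$. Along the fibers of $a$ we have $|d\psi|\preceq\delta_0^{C_2-3C_1}$, so $d\bp_2$ is negligible. The residues of their tangent spaces therefore form the kernel of the residue of $d(\bp_1,\bp_2)$.

Complete $a$ to uniform coordinates $(a,v)$, and let $\cC$ be the class of uniform functions. Take $\mathbb B$ in the middle half of $U$. From $G_0$ and small multiples of $v$, choose $g$ with $|\det d_vg|$ maximal. If $\rho_0\succeq1$, take $\kappa:=g$.

Otherwise apply Lemma \ref{roomlem} to $\partial\psi/\partial g$, to the density of $w\,dx$ in the coordinates $(a,g)$, and to the indicator of the piece of level $i_0$. Take $\rho_0\prec r\le\min\{\rho,\rho_0/\delta_0\}$. Passing from $\mathbb B$ to $\mathbb B_r$ does not change $\pi_1$, and it changes $\psi$ by $\preceq\delta_0^{C_1+2}$. By \eqref{compare} and the injectivity of $\psi$ on its base, $\pi_2\mathbb B_r\subset\pi_2\Phi(U)$. But $w(\mathbb B_r)\succ w(\Phi(U))$, contrary to \eqref{critical}.
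\end{proof}

\subsection{Propagation of jets}

Let $j(s)=1$ for odd $s$ and $j(s)=2$ for even $s$. The space of chains
\[ Z_k:=\{(z_0,\ldots,z_k)\in U^{k+1}:\ \bp_{j(s)}z_{s-1}=\bp_{j(s)}z_s,\ 1\le s\le k\} \]
is a tame manifold, with endpoint map $y_k:=\pi_{j(k+1)}\Phi(z_k)$. Let $v_s$ be fiber coordinates of $\Phi(z_s)$ for $\pi_{j(s)}$, taken on a uniform piece of $X$. Then $(z_0,v_1,\ldots,v_k)$ is a coordinate system on $Z_k$, though not a tame one. Let $\cC_k$ be the class of uniform functions of
\[ z_0,\quad (\partial^\alpha\Phi(z_0))_{|\alpha|\le r},\quad v_1,\ldots,v_k, \]
with $r$ arbitrary but independent of $i$. This class contains each $\Phi(z_s)$, and by cell decomposition it is closed under differentiation. Its members depend on the chart $\Phi$ only through a finite jet at $z_0$.

\begin{lemma} \label{jetlem}
For each $k$, some ball in $Z_k$ has a tame coordinate system consisting of $z_0$ and other members of $\cC_k$.
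\end{lemma}

\begin{proof}
This is trivial for $k=0$. Let $a$ be such a system on a ball in $Z_k$, and let $\mathbb B$ be a ball of $Z_{k+1}$ above it. Put $v:=v_{k+1}$, $y:=y_{k+1}$, $j:=j(k+2)$, and $\cC:=\cC_{k+1}$. A pair $(a,v)$ determines a point of $X$ above $y_k$, even when it lies outside $\mathbb B$.

By Lemma \ref{kernellem}, some components $\beta$ of $(a,\kappa\circ\Phi(z_{k+1}))$ complete $\bp_j(z_{k+1})$ to a tame coordinate system on $\mathbb B$. The fields $\zeta_l:=\partial/\partial\beta_l$, taken at fixed $y$, are tame, commute, and preserve $\cC$. Apply Lemma \ref{wronlem} to the list consisting of $a$, $G_0$, and small multiples of $v$. The resulting module over the valuation ring has a basis $d\mathfrak g=(da,dg)$, with $g$ chosen among the $\zeta^\alpha G$. In the coordinates $\mathfrak g$, the coefficients $\zeta_l\mathfrak g$ of the fields are bounded on $\mathbb B$, and so are their first derivatives. It suffices to show that $\rho_0\succeq1$.

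Suppose otherwise. Let $\mathfrak m$ be the measure $w\,da\,dv$, where $w$ denotes the density of $w\,dx$ in the coordinates $(y_k,v)$. Apply Lemma \ref{roomlem} to $\zeta_l\mathfrak g$, to $\partial(\zeta_l\mathfrak g)/\partial\mathfrak g$, to $\det\partial(\beta,y)/\partial\mathfrak g$, and to the density of $\mathfrak m$ in the coordinates $\mathfrak g$. Choose $\rho_0\prec r\prec\min\{\rho,1\}$. Let $\mathbb B'$ be the middle half of $\mathbb B$, and normalize $\mathfrak m(\mathbb B')=1$. Then $\mathfrak m(\mathbb B'_r)\succ1$.

Since $a$ is a tame submersion and $g$ is tame, $\mathbb B_\rho$ contains the $\mathfrak g$-ball of radius $3r$ about each point well inside $\mathbb B$. On $\mathbb B_\rho$ the fields and their $\mathfrak g$-derivatives are bounded. Compare a trajectory of $\sum t_l\zeta_l$ starting in $\mathbb B'_r$ with the nearby trajectory starting in $\mathbb B'$. By Gr\"onwall's inequality there is $t_*\succeq1$ such that, for $|t|\le t_*$, they stay within $3r$ of each other for unit time. So these trajectories sweep out a set $\Xi$ with $\mathbb B'_r\subset\Xi\subset\mathbb B_\rho$.

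Along the trajectories, $y$ is constant and $\beta$ is translated by $t$. Each value of $y$ on $\Xi$ is thus attained for a set of $\beta$ of measure $\succeq1$. The measures $\mathfrak m$ and $d\beta\,dy/J_j$ agree up to bounded factors on $\mathbb B$, and hence on $\mathbb B_\rho$. Therefore $|y(\Xi)|/J_j\preceq\mathfrak m(\Xi)$. On the other hand, the image of $\mathfrak m$ in $X$ is $\preceq w\,dx/w(\Phi(U))$, and $y_k$ remains in the projection of $\Phi(U)$. So \eqref{critical} gives
\[ \mathfrak m(\Xi)\preceq(|y(\Xi)|/J_j)^{c_j}\preceq\mathfrak m(\Xi)^{c_j}. \]
Since $c_j<1$ and $\mathfrak m(\Xi)\succ1$, this is impossible.
\end{proof}

We can now prove \eqref{goal}. Fix an even $k$ with $n\theta^k<\frac12$. Let $a$ be given by Lemma \ref{jetlem} on a ball centered at $z^*$. Fix $z_0=z_0^*$, and for small $R\succeq1$ take the component containing $z^*$ of
\[ \{(v_1,\ldots,v_k):|a-a(z^*)|<R\}. \]
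This set is uniform, because the jet of $\Phi$ at $z_0^*$ is now a finite list of parameters. It lies in $Z_k$, because $a$ is a tame coordinate system. Let $S^*\subset\pi_1\Phi(U)$ be its image under $y_k$, and let $\bar S$ be its image under $\bp_1(z_k)$. By the tube estimate, \eqref{goal} follows once $|\bar S|\succeq1$.

Suppose instead that $|\bar S|\le\rho$ for some negligible $\rho>0$. Choose small balls $B_s$ about $z_s^*$, of increasing radii $\succeq1$, with $\bp_{j(s)}B_{s-1}\subset\bp_{j(s)}(\frac12B_s)$. Let $H_0$ be the ball of radius $\rho$ about $z_0^*$, and put $H_s:=B_s\cap\bp_{j(s)}^{-1}\bp_{j(s)}H_{s-1}$. Then $|H_s|\succeq|\bp_{j(s)}H_{s-1}|$, so \eqref{critical} gives
\[ |\bp_{j(s+1)}H_s|\succeq|\bp_{j(s)}H_{s-1}|^\theta. \]
Hence $|\bp_1H_k|\succeq\rho^{1/2}$. But $\bp_1H_k$ lies within distance $\preceq\rho$ of the admissible set $\bar S$, so its measure is $\preceq\rho$. This contradiction proves \eqref{goal} and Proposition \ref{propB}.

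\section{Applications} \label{appsec}

Theorem \ref{modelthm} is the case of Theorem \ref{mainthm} in which $x=(y,t)$ and $\pi_2(x)=y$. The first part of Theorem \ref{edgethm} is also immediate, since its two hypotheses bound the two quotients \eqref{quot} for all sets.

For the second part, allow all real powers in definable formulas. Let the endpoints of the segment correspond to the exponent pairs $c'$ and $c''$, with $T$ bounded at $c'$. Fix a sized family, and write $\varphi_c$ for \eqref{phidef} at the exponent pair $c$.

The function $\varphi_{c''}$ is bounded. Otherwise it would tend to infinity along a definable curve, on which $m$, $b$, and $V$ are asymptotic to powers. Then $\varphi_c$ would be unbounded for all $c$ near $c''$, contrary to Lemma \ref{clusterlem} at nearby points of $\mathcal R$. So for $c=(1-s)c'+sc''$ with $0<s<1$,
\[ \varphi_c=\varphi_{c'}^{1-s}\varphi_{c''}^s\lesssim\varphi_{c'}^{1-s}. \]
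By Lemma \ref{clusterlem} at $c'$, the right side has bounded sum over the net. This proves \eqref{sizedtest} at $c$, and its dual follows in the same way. These are the only hypotheses used in Sections \ref{redsec}--\ref{secB}, so $T$ is bounded at $c$.

\section{Appendix: From fields of planes to foliations} \label{algsec}

Let $\cF$ be a countable field of characteristic zero with commuting derivations $\partial_1,\ldots,\partial_N$ and elements $\xi_a$ such that $\partial_a\xi_b=\delta_{ab}$. Put $\Omega:=\bigoplus_a\cF\,d\xi_a$ and $dg:=\sum_a\partial_ag\,d\xi_a$. For $j=1,2$, let $\Omega_j\subset\Omega$ have as a basis the differentials of an $N_j$-tuple $y^j$.

\begin{proposition} \label{algprop}
Let $A_j\subset\Omega_j$ be spanned by forms $\sum_lb_l\,dg_l$ with $db_l,dg_l\in\Omega_j$. Suppose that $0<\dim(A_1+A_2)\le c_1\dim A_1+c_2\dim A_2$. Then, after reordering the $\xi_a$, there are a countable purely transcendental extension $\cG$ and commuting derivations $D_1,\ldots,D_e$ of $\cG$ such that:
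\begin{itemize}
\item $D_a\xi_b=\delta_{ab}$ for $b\le e$, and $D_ag=\sum_b\partial_bg\,D_a\xi_b$ for $g\in\cF$;
\item the field $\cF(D^\alpha\xi)$ generated by all derivatives of $\xi$ is finitely generated over $\cF$;
\item with $e_j$ the rank of the matrix $(D_ay^j)$,
\begin{equation} e-c_1e_1-c_2e_2>N-c_1N_1-c_2N_2. \label{gain} \end{equation}
\end{itemize}
\end{proposition}

\subsection{Models}

For a countable purely transcendental extension $\cG$, let $\hat M$ be the $\cG$-space with basis the $d\xi_a$ and the differentials of the new variables. A subspace $P$ is \emph{closed} if $dP\subset P\wedge\hat M$. In that case $d$ descends to the exterior algebra of $M:=\hat M/P$. Let $W$ and $W_j$ be the spans of $\Omega$ and $\Omega_j$ in $M$.

A \emph{model} is such a quotient with $m\ge0$ commuting degree-zero derivations $\nabla_1,\ldots,\nabla_m$ of $\bigwedge M$ which commute with $d$. We require that $M$ be torsion-free and generated by $W$ over the Noetherian domain $\cD:=\cG[\nabla]$. Put $M_j:=\cD W_j$ and
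\[ F(M):=\rk M-c_1\rk M_1-c_2\rk M_2, \]
where ranks are over $\cD$. This takes finitely many values; let $F^*$ be the largest. Define $F(W)$ in the same way with dimensions. For any closed $P$ we have $F(W)\le F^*$, since dividing by exact forms complementary to $W$ gives a model with $m=0$. Two facts about models will be used.

First, let $P$ be a submodule and $P^+$ its saturation, so that $P^+/P$ is the torsion of $M/P$. \emph{If $dP\subset P^+\wedge M$, then $P^+$ is closed.} Indeed, $d:P^+\to\bigwedge^2(M/P^+)$ is $\cD$-linear and annihilates $P$, so its image is torsion. But $M/P^+$ embeds in a free module, and the tensor product over $\cG$ of a free module with any module is free. So the target is torsion-free. The argument does not need $M$ to be torsion-free, and so we may always divide by torsion.

Second, let $\cG_j:=\{g:dg\in M_j\}$, and call the $\cG_j$-combinations of $d\cG_j$ \emph{flat}. Flat forms span $M_j$, are preserved by $\nabla$, and have differentials in $\bigwedge^2M_j$. They are independent over $\cG$ whenever they are independent over $\cG_j$. For if $dg=\sum\alpha_l\,dg_l$, with $g,g_l\in\cG_j$ and the $dg_l$ independent, then $\sum d\alpha_l\wedge dg_l=0$, and so $\alpha_l\in\cG_j$.

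\begin{lemma} \label{modellem}
Let $M$ be a model with $F(M)=F^*$.
\begin{itemize}
\item[(i)] If $P_j\subset M_j$ are submodules spanned by flat forms, not both zero, then $\rk(P_1+P_2)>c_1\rk P_1+c_2\rk P_2$.
\item[(ii)] $M$ is free on any basis of $W$.
\end{itemize}
\end{lemma}

\begin{proof}
We induct on $\rk M$, the case of rank zero being trivial.

\emph{Proof of (i).} Suppose that the inequality fails, and let $P$ be the saturation of $P_1+P_2$. We construct the model of generic curves annihilated by $P$. Choose exact forms $dv_l$ giving a $\cG$-basis of $M/P$. Adjoin variables $v_l^{(k)}$, $k\ge1$, to obtain a field $\cG'$, and put $v_l^{(0)}:=v_l$. Let $M'_0:=\cG'\otimes M$, and let $M'_k$ be its direct sum with the span of the $dv_l^{(s)}$, $1\le s\le k$. On $M':=\bigcup M_k'$, define a contraction $\iota$ and a derivation $\nabla'$ by
\[ \iota P=0,\qquad \iota\,dv_l^{(k)}=v_l^{(k+1)},\qquad \nabla':=d\iota+\iota d. \]
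Extend the old derivations by $\nabla_av_l^{(k)}:=\nabla'^k\nabla_av_l$. Since $P$ is a submodule, they commute with $\iota$, hence with $\nabla'$ and with each other.

For $k\ge1$, $\nabla'^k$ induces a $\cG'[\nabla]$-isomorphism $M'_0/\cG'P\to M'_k/M'_{k-1}$. So over $\cG'[\nabla,\nabla']$, the module $M'$ is generated by $W$ and has rank $\rk M-\rk P$. For flat $\omega\in P_j$, we have $\nabla'\omega=\iota\,d\omega\in\cG'M_j$. Hence $\rk M_j'\le\rk M_j-\rk P_j$. Dividing by torsion gives a model $M''$ of smaller rank with $F(M'')\ge F^*$. By induction it is free on a basis of its subspace $W''$.

The image of $M'_0$ in $M''$ is $\cG'[\nabla]W''$. For $\omega\in P$, both $\omega$ and $\nabla'\omega=\iota\,d\omega$ lie in $M'_0$, so freeness forces $\omega$ to map to zero. Thus $\cG'\otimes(M/P)$ maps onto $\cG'[\nabla]W''$. This map is injective, because the ranks agree and the source is torsion-free. It follows that $\iota\,d\omega\in\cG'P$ for $\omega\in P$. As the $v_l^{(1)}$ are independent variables, $d\omega\in P\wedge M$. That is, $P$ is closed.

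Now $M/P$ is a model, and $F(M/P)\le F^*$ forces $\rk(P\cap M_j)=\rk P_j$. So $P\cap M_j\subset P_j^+$. For flat $\omega\in P_j$,
\[ \textstyle d\omega\in\bigwedge^2M_j\cap(P\wedge M)=(P\cap M_j)\wedge M_j, \]
and hence $P_j^+$ is closed. Put $a_j:=\rk P_j$ and $r:=\rk(P_1\cap P_2)$. The inequalities $F(M/P_j^+)\le F^*$ give $(1-c_1)a_1\ge c_2r$ and $(1-c_2)a_2\ge c_1r$. Our assumption was that $(1-c_1)a_1+(1-c_2)a_2\le r$. Since $c_1+c_2>1$, this forces $r=0$ and then $a_1=a_2=0$, which is a contradiction.

\emph{Proof of (ii).} We may assume $m\ge1$. A \emph{triple} is a subspace $U\subset W$ together with $\cG_j$-spaces $U_j\subset U\cap W_j$ of flat forms. Put $F(U):=\dim U-\sum c_j\dim U_j$. Let $s_k$ be the number of monomials of degree $k$ in $\nabla$. Filter $\cD U$ and $\cD U_j$ by order. The $k$-th graded piece is a quotient of the triple $U^{\oplus s_k}$ by a subtriple $R_k$, and
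\begin{equation} \rk\cD U-\sum_jc_j\rk\cD U_j=F(U)-\lim_{k\to\infty}\frac{F(R_k)}{s_k}. \label{symbol} \end{equation}
Intersecting with partial sums filters $R_k$ by $s_k$ subtriples of $U$, and $F$ is additive along this filtration.

Suppose that some nonzero triple has $F(U)\le0$. Choose one with $\dim U$ minimal, and then with $F(U)$ minimal. All its subtriples have $F\ge F(U)$, so \eqref{symbol} is nonpositive. This contradicts (i). Hence $F(U)\ge\gamma\dim U$ for all triples and some $\gamma>0$. Applying \eqref{symbol} to $W$ gives
\[ F^*=F(M)\le F(W)-\gamma(\dim W-\rk M). \]
Since $F(W)\le F^*$, we get $\rk M=\dim W$. The surjection $\cD\otimes W\to M$ is therefore injective.
\end{proof}

\subsection{Proof of Proposition \ref{algprop}}

By Lemma \ref{modellem}(i) and the hypothesis, the model $\Omega$ has $F(\Omega)<F^*$. By (ii), $F^*$ is attained by a model $W=\hat M/P$ with $m=0$. Let $d\xi_1,\ldots,d\xi_e$ be a basis of $W$, and let $D_a$ be the dual derivations. They commute because $P$ is closed, and \eqref{gain} holds.

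It remains to prove finite generation. Lie differentiation makes $P$ a module over $\cG[D]$. Let $Q$ and $Q_j$ be the submodules generated by $P\cap\cG\Omega$ and $P\cap\cG\Omega_j$. Each $d(D^\alpha\xi)$ lies in $\cG\Omega+Q$. So if $\dim Q<\infty$, the field $\cF(D^\alpha\xi)$ has finite transcendence degree. It is then finitely generated, since it lies in the field generated by finitely many of the variables.

Choose components $y'$ of $y^j$ giving a basis of $W_j$, and complete them by some of the $\xi_a$. Let $D',D''$ be the dual derivations. The $D''$ span the space $K_j$ of combinations of the $D_a$ which annihilate $y^j$. The module $Q_j$ is spanned by the forms
\[ \omega_g:=dg-\sum_aD'_ag\,dy'_a,\qquad g \mbox{ a component of } D'^\alpha y^j. \]
They satisfy $d\omega_g=-\sum_a\omega_{D'_ag}\wedge dy'_a$, and their Lie derivatives along $D''$ vanish. Thus $Q_j$ is closed, and the symbols of $K_j$ annihilate its graded module.

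Replace $P$ by $Q_1$. If $\dim W$ increases by $l$, then $\dim W_1$ is unchanged and $\dim W_2$ increases by at most $l$. Since $c_2<1$, maximality gives $l=0$. So $Q=Q_1$, and likewise $Q=Q_2$.

Next, let the iterated brackets of $K_1$ and $K_2$ span a space of dimension $e'$. Its annihilator is closed, and it gives a model with $F=F^*+(c_1+c_2-1)(e-e')$. So $e'=e$.

Gabber's theorem \cite{gabber} applies to a finitely generated module over a filtered $\mathbb Q$-algebra whose graded algebra is commutative and Noetherian. It states that the radical of the annihilator of the graded module, which does not depend on the good filtration, is closed under the Poisson bracket. For $Q$, this ideal contains the symbols of $K_1$ and $K_2$, and hence those of all the $D_a$. Therefore $\dim Q<\infty$. \qed

\end{document}
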